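\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Real numbers of sublinear complexity and Mahler's classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an irrational real number whose $b$-adic expansion contains $O(\ell)$ distinct blocks of length $\ell$ is either a Liouville number or an $S$-number. Thus no $T$-number has sublinear complexity. Becker's conjecture on automatic real numbers is a special case.
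\end{abstract}
\maketitle

\section{Introduction}

A real number can be ranked by how hard it is to produce its digits, or by how well it is approximated by algebraic numbers. Adamczewski and Cassaigne \cite{AC} asked how these two rankings are related. They showed that a finite automaton never generates a Liouville number, and they drew attention to a conjecture of Becker: in Mahler's classification, every irrational automatic number should be an $S$-number, like almost every real number.

Automatic sequences form a countable part of a much larger family, the sequences of \emph{sublinear complexity}, which have $O(\ell)$ distinct blocks of length $\ell$. This is the lowest order of growth that an irrational expansion can have. The family also contains the Sturmian sequences, the codings of interval exchanges, the linearly recurrent sequences and the fixed points of primitive morphisms. The corresponding irrational numbers are transcendental \cite{AB07,ABL}, and Adamczewski and Bugeaud \cite{AB11} proved that each of them is a Liouville number, an $S$-number or a $T$-number. Both results rest on the Subspace Theorem.

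Our purpose is to complete this classification by excluding the $T$-numbers. In this generality there is no functional equation to which Mahler's method could be applied, and we do not use the Subspace Theorem. We first show that very good algebraic approximations to the number produce an algebraic \emph{function} whose expansion contains a long concatenation of a few long blocks. We then prove, by means of holomorphic motions and potential theory, that no such function exists.

The results are stated in Section~\ref{res} and compared with earlier work in Section~\ref{class}. Section~\ref{words} contains what we need about words. The passage from numbers to functions is made in Section~\ref{transfer}, and the theorem on algebraic functions is proved in Sections~\ref{motions} and~\ref{proofalg}. We close with some remarks.

\section{Main results}\label{res}

Let $b\geq2$ be an integer and let $\xi=\sum_{i\geq1}a_ib^{-i}$, with $a_i\in\{0,\ldots,b-1\}$. We write $p(\ell)$ for the number of distinct factors of length $\ell$ of ${\bf a}=a_1a_2\ldots$ The number $\xi$ has sublinear complexity in base $b$ if there is an integer $c$ with $p(\ell)\leq c\ell$ for all $\ell\geq1$.

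\begin{theo}\label{main}
An irrational real number of sublinear complexity in some integer base is either a Liouville number or an $S$-number.
\end{theo}

Automatic sequences have sublinear complexity \cite{Co}, and automatic numbers are not Liouville numbers \cite{AC}. Becker's conjecture follows.

\begin{coro}
Every irrational automatic real number is an $S$-number.
\end{coro}

We shall prove a more precise statement, which also applies when $\xi$ is a Liouville number. The height of an algebraic number is here the largest modulus of the coefficients of its minimal polynomial over $\mathbb Z$.

\begin{theo}\label{measure}
For all integers $b\geq2$ and $c\geq1$ there is a constant $A$ with the following property. Let $\xi$ be irrational with $p(\ell)\leq c\ell$ for all $\ell\geq1$, and let $n\geq2$. If $H$ is large enough in terms of $\xi$ and $n$, then
$$|\xi-\beta|\geq H^{-An}$$
for every algebraic number $\beta$ of degree exactly $n$ and height at most $H$.
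\end{theo}

The main ingredient is the following result, in which $\ord$ is the order at $z=0$. What matters is that $M$ does not depend on $n$ or $h$.

\begin{theo}\label{alg}
For all integers $b,C\geq2$ there is an integer $M$ with the following property. Let $Q\in\C[z,y]$ have degree $n\geq2$ in $y$, degree at most $h$ in $z$, where $h\geq1$, and non-zero discriminant in $y$. Let $s\geq Mnh$. To each letter $a$ of an alphabet with at most $C$ letters, attach a monomial $m_a=b^{j_a}z^{\ell_a}$, with $j_a\in\mathbb Z$ and $s/C\leq\ell_a\leq Cs$, and a Laurent polynomial $X_a$ with exponents in $[-Cs,Cs]$. Let $\mu_0$ be a monomial of non-negative degree and let $y_0$ be a Laurent polynomial of degree at most $\deg\mu_0+Cs$. Given a word $a_0\ldots a_{M-1}$, set
$$\mu_{k+1}=\mu_km_{a_k},\qquad y_{k+1}=y_k+\mu_kX_{a_k}.$$
If a Puiseux root $\beta$ of $Q$ satisfies $\ord(\beta-y_M)\geq\deg\mu_M-Cs$, then one of the rational functions
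\begin{equation}\label{periodic}
y_k+\frac{y_l-y_k}{1-\mu_l/\mu_k},\qquad 0\leq k<l\leq M,
\end{equation}
is a root of $Q$.
\end{theo}

\section{The classification of Mahler}\label{class}

Let $w_n(\xi)$ be the supremum of the numbers $w$ such that $0<|P(\xi)|\leq H(P)^{-w}$ for infinitely many integer polynomials $P$ of degree at most $n$, where $H(P)$ is the height of $P$. A transcendental number is an $S$-number if $w_n(\xi)=O(n)$. It is a $U$-number if some $w_n(\xi)$ is infinite, and a $T$-number in the remaining case. The Liouville numbers are those with $w_1(\xi)=\infty$.

Koksma's exponent $w_n^*(\xi)$ is defined in the same way from the inequality $0<|\xi-\beta|\leq H(\beta)^{-w-1}$, and $w_n\leq w_n^*+n-1$ (see \cite{Bu}). Taking $\beta=\xi$ in Theorem~\ref{measure} shows that $\xi$ is transcendental. That theorem then gives
$$w_n(\xi)\leq\max\{w_1(\xi),An\}+n-1,$$
which proves Theorem~\ref{main}.

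Let us compare this with what was known. Following an idea of Baker \cite{Ba}, $U$-numbers were excluded in \cite{AC} for automatic sequences satisfying an overlap condition, and in \cite{AB11} for all non-Liouville numbers of sublinear complexity. The bound for $w_n$ in \cite{AB11} grows faster than any power of $n$. For values of Mahler functions, Galochkin \cite{Ga} obtained $S$-numbers when the functional equation has order one (see also \cite{Ni}). For arbitrary Mahler functions, Adamczewski and Faverjon \cite{AF} recently proved that $w_n=O(n^\tau)$, where $\tau$ is a transcendence degree attached to the function. They state the linear bound as a conjecture.

\section{Words of sublinear complexity}\label{words}

In this section and the next, $\xi$ is as in Theorem~\ref{measure} and $R=2c$. We call $\ell$ \emph{good} if $p(\ell+1)-p(\ell)\leq R$. Since $p(2m)\leq Rm$, every interval $[m,2m)$ contains a good integer.

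Fix a good $\ell$. For each factor $U$ of length $\ell$, select one factor of length $\ell+1$ beginning with $U$, the \emph{default extension} of $U$. If the least period of $U$ is at most $\ell/2$ and the extension with this period is a factor of ${\bf a}$, we select that one. The factors of length $\ell+1$ that were not selected are called \emph{exceptional}; there are at most $R$ of them. A \emph{mark} is a position $j$ of ${\bf a}$ at which an exceptional word $W(j)$ ends.

\begin{lem}\label{dec}
The following holds, with constants depending only on $b$ and $c$.
\begin{itemize}
\item[\rm (i)] Two occurrences of the same exceptional word are more than $\ell/2$ apart.
\item[\rm (ii)] There are rationals $x_\emptyset$ and $x_W$, for $W$ exceptional, of logarithmic height $O(\ell)$, such that
$$\xi_i:=x_\emptyset+\sum_{\text{marks }j\leq i}b^{-j}x_{W(j)}$$
satisfies $|\xi-\xi_i|\leq b^{-i}$ for all $i\geq\ell$.
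\item[\rm (iii)] If $\ell'\leq\ell$ is good, the rationals attached to $\ell$ are linear combinations of those attached to $\ell'$. Each coefficient is a sum of $O(\ell/\ell')$ terms $\pm b^e$ or $\pm b^e/(1-b^{-e'})$, with $e,e'=O(\ell)$.
\end{itemize}
\end{lem}

\begin{proof}
If (i) failed, an exceptional word $Ua$ would have a period $d\leq\ell/2$. By the theorem of Fine and Wilf, the least period of $U$ divides $d$. It is thus a period of $Ua$, and $Ua$ is the default extension of $U$, a contradiction.

Starting from $U$ and always following default extensions, we obtain an eventually periodic continuation whose preperiod and period have total length at most $p(\ell)$. Let $T(U)\in[0,1]$ be the number with these digits. Put $U_i=a_{i-\ell+1}\ldots a_i$ and $\xi_i=0.a_1\ldots a_i+b^{-i}T(U_i)$. Then
$$b^i(\xi_i-\xi_{i-1})=a_i+T(U_i)-bT(U_{i-1}).$$
This vanishes unless $i$ is a mark, in which case it depends only on $W(i)$. This gives (ii), with $x_\emptyset=\xi_\ell$.

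The formula in (ii) applies to any infinite word whose factors of length $\ell+1$ occur in ${\bf a}$, and its constant term depends only on the first $\ell$ letters. Now $x_\emptyset$ is the value of such a word which is eventually periodic and begins with $U_\ell$. Likewise, $b^{-\ell-1}x_W$ is the difference of the values of two eventually periodic words of this kind with the same first $\ell$ letters. Applying the formula for $\ell'$ to these words and using (i), we get (iii).
\end{proof}

\begin{lem}\label{blocks}
Given a function $M$ from the positive integers to themselves, there is a constant $C_1=C_1(c,M)$ with the following property. For every good $\ell$, there are an integer $2\leq C\leq C_1$ and positions $\ell\leq i_0<\cdots<i_{M(C)}\leq C_1\ell$ such that $2\ell/C\leq i_{k+1}-i_k\leq C\ell/2$ and at most $C$ of the words $a_{i_k-\ell+1}\ldots a_{i_{k+1}}$ are distinct.
\end{lem}

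\begin{proof}
Put $C_0=2c+4$ and $K=(M(C_0)+3)(c+1)$. Suppose first that $[\ell,C_1\ell]$ contains $K\ell$ consecutive positions without a mark. After at most $c\ell$ of them, the sequence $U_i$ becomes periodic with period at most $c\ell$. We take $C=C_0$, and for the $i_k$ an arithmetic progression whose difference is the least multiple of this period that is at least $\ell$.

Otherwise, take every $R$-th mark beyond $2\ell$. The gaps lie in $(\ell/2,RK\ell]$. The $k$-th word is determined by the factor of length $m=(RK+1)\ell+1$ that begins with the occurrence of $W(i_k)$. Such a factor occurs at each of the first $\ell$ offsets in some factor of length $m+\ell$. By Lemma~\ref{dec}(i), there are thus at most $2Rp(m+\ell)/\ell$ of them. This determines $C$, and we then choose $C_1$ large enough.
\end{proof}

\section{Proof of the main results}\label{transfer}

We now deduce Theorem~\ref{measure} from Theorem~\ref{alg}. Let $A$ be large in terms of $b$ and $c$. Assume that there are algebraic numbers $\beta_\nu$ of degree $n\geq2$ and height at most $H_\nu\to\infty$ with $|\xi-\beta_\nu|<H_\nu^{-An}$. Put $N=\log H_\nu/\log b$.

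\subsection{Two lemmas of linear algebra}
Fix a non-principal ultrafilter on the indices $\nu$. Limits are taken along it, and sequences that agree on one of its sets are identified. For a sequence $\gamma$ of algebraic numbers, we set
$$\hgt\gamma=\lim\frac{h(\gamma_\nu)}{\log H_\nu},\qquad\val\gamma=-\lim\frac{\log|\gamma_\nu|}{\log H_\nu},$$
where $h$ is the absolute logarithmic Weil height. We use $\hgt$ for points of affine space as well. The sequence $\beta=(\beta_\nu)$ has $\hgt\beta\leq1/n$.

Let $\F$ be the field of sequences of rationals of finite height. Its subfield $\Bbbk$ of elements of height zero is algebraically closed in $\F$. Liouville's inequality reads
\begin{equation}\label{liou}
|\val\gamma|\leq\hgt\gamma\ \text{ on }\F^*,\qquad|\val\gamma|\leq n\hgt\gamma\ \text{ on }\F(\beta)^*.
\end{equation}

A \emph{monomial} is an element $b^{-e}$, where $e$ is a sequence of integers with $e=O(N)$. Its valuation is $\lim e/N$, and this determines it up to $\Bbbk^*$. Let $\cR$ be the $\Bbbk$-span of the monomials and let $\LL$ be the fraction field of $\cR$. An element of $\cR$ is uniquely a sum of terms with distinct valuations, and these valuations form its \emph{support}. A tuple with supports in $[0,t]$ has height at most $t$. Any finite subset of $\cR$ lies in a Laurent polynomial ring $\Bbbk[z_1^{\pm1},\ldots,z_m^{\pm1}]$, where the $z_j$ are monomials with $\mathbb Q$-linearly independent valuations.

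\begin{lem}\label{dir}
Consider a $p\times q$ matrix over $\cR$, a number $t>0$ and an interval $I$ of length less than $qt/p$. There is a non-zero vector with supports in $[0,t]$ whose image has no term with valuation in $I$.
\end{lem}

\begin{proof}
Let $\eta>0$ and let $\Gamma$ be the group generated by $\eta$ and by the supports of the entries. There is a finite set $S\subset\Gamma/\eta\mathbb Z$ whose translates by these supports cover at most $(1+\eta)|S|$ classes. We allow the terms with valuation in $[0,t]$ and class in $S$. This gives at least $q|S|(t/\eta-1)$ unknowns in $\Bbbk$ and at most $p(1+\eta)|S|(|I|/\eta+1)$ equations. It suffices to take $\eta$ small.
\end{proof}

\begin{lem}\label{key}
Let $(e_1,\ldots,e_d)\in\F^d$ have height at most $\eps$, with $\eps>0$. If the $e_j$ are linearly dependent over $\LL$, they satisfy a non-trivial relation whose coefficients have supports in $[0,4d\eps]$. Otherwise, for all $g_j\in\LL$ not all zero,
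$$\Big|\val\sum g_je_j-\min\val g_j\Big|\leq5d\eps.$$
\end{lem}

\begin{proof}
Suppose that $g_j\in\cR$, $\min\val g_j=0$ and $\val\sum g_je_j>5d\eps$. It is enough to derive a relation with supports in $[0,t]$, where $t=4d\eps$. By Lemma~\ref{dir}, there is $g\neq0$ with support in $[0,t]$ such that no $gg_j$ has a term in $(t,t+3\eps]$. Let $g_j'$ be the part of $gg_j$ supported in $[0,t]$. The $g_j'$ are not all zero. The sum $\sum g_j'e_j$ has height at most $t+\eps$ and valuation greater than $t+\eps$, so it vanishes by \eqref{liou}.
\end{proof}

\subsection{The field generated by the blocks}
For $\eps\in\{4^{-1},4^{-2},\ldots\}$, choose good integers $\ell\in[\eps N,3\eps N]$. Lemma~\ref{dec} gives at most $R+1$ elements $x_W\in\F$, including $x_\emptyset$, of height $O(\eps)$. By part (iii) of that lemma, their span over $\LL$ increases as $\eps$ decreases. For small $\eps$ it is therefore a fixed space $\mathcal M$, of dimension $r\leq R+1$.

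Put $\K=\LL(\mathcal M)$, and let $\mathcal E_m$ be the $\LL$-span of the products of at most $m$ elements of $\mathcal M$. For each small $\eps$, choose among the $x_W$ a basis $x_1,\ldots,x_r$ of $\mathcal M$, and among these a transcendence basis $\tau$ of $\K/\LL$. From now on, the constants in $O(\eps)$ may depend on everything but $\eps$.

The dimension of $\mathcal E_m$ is $O(m^{|\tau|})$. Hence each $x_a$ satisfies a non-trivial equation over $\LL[\tau]$ whose total degree is bounded independently of $\eps$. By Lemma~\ref{key}, its coefficients may be taken with supports in $[0,O(\eps)]$. After differentiating the equation if necessary, $x_a$ is a simple root of it. Let $\partial_j=\partial/\partial\tau_j$ be the derivations of $\K(\beta)$ over $\LL$. Implicit differentiation shows that the derivatives of bounded order of the $x_a$ have height $O(\eps)$.

We also need a geometric height. Scale a non-zero polynomial over $\LL(\tau)$ so that its coefficients are coprime elements of a ring $\Bbbk(\tau)[z_1^{\pm1},\ldots,z_m^{\pm1}]$. Its \emph{width} is then the diameter of the union of their supports. The width of a single Laurent polynomial is the diameter of its support. For $\gamma$ algebraic over $\LL(\tau)$, let $\mathfrak h(\gamma)$ be the width of its minimal polynomial divided by its degree. This is the Weil height for the product formula whose places are the two ends of the support and the prime Laurent polynomials, weighted by their widths. It has the usual properties of a height over a function field, and $\mathfrak h(x_a)=O(\eps)$.

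\begin{lem}\label{reg}
The field $\LL$ is algebraically closed in $\K$.
\end{lem}

\begin{proof}
Let $\gamma\in\K$ be algebraic over $\LL$, with minimal polynomial defined over $\LL_0=\Bbbk(z_1,\ldots,z_m)$. Suppose that $\LL_0(\gamma)/\LL_0$ is ramified at a prime Laurent polynomial $\pi$. When we adjoin further monomials and $\tau$, this $\pi$ remains squarefree and each of its factors remains ramified. Hence $\pi$ divides the product of the leading coefficients and the discriminants of the minimal polynomials of the $x_a$ over $\LL(\tau)$. Its width is thus $O(\eps)$ for all small $\eps$, which is absurd.

By purity of the branch locus, $\gamma$ defines an \'etale cover of a torus. Over $\overline\Bbbk$, such a cover is split by extracting roots of the $z_j$. These roots lie in $\overline\Bbbk\LL$, as one sees by Euclidean division of the exponents. Since $\F$ and $\overline\Bbbk$ are linearly disjoint over $\Bbbk$, we get $\gamma\in\overline\Bbbk\LL\cap\F=\LL$.
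\end{proof}

\subsection{An equation for $\beta$}
Let $\xi'=\xi_i$ with $i=\lfloor AnN\rfloor$. By Lemma~\ref{dec}, we have $\xi'\in\mathcal M$ and $\val(\xi'-\beta)\geq An$. Fix $m$ such that $\dim\mathcal E_{m+8n}\leq2\dim\mathcal E_m$. Choose bases of these two spaces made of products of the $x_a$, and denote that of $\mathcal E_m$ by $(e_j)$.

By Lemma~\ref{key}, the elements $e_j\xi'^i$, $0\leq i\leq8n$, have coordinates of valuation at least $-O(\eps)$. After clearing denominators, Lemma~\ref{dir} with $t=8$ gives a non-zero polynomial
$$P(y)=\sum_{i=0}^{8n}\sum_jg_{ij}e_jy^i,$$
where the $g_{ij}$ have supports in $[0,8]$, such that $\val P(\xi')\geq32n$. Then $\val P(\beta)\geq32n$, while $\hgt P(\beta)\leq16+O(\eps)$. By \eqref{liou}, $P(\beta)=0$.

Replacing $P$ by one of its derivatives in $y$, we may assume that $\beta$ is a simple root. Then
$$\val P_y(\beta)\leq17n,\qquad\val P(\xi')\geq An-O(\eps).$$
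Let $\Lambda_1,\ldots,\Lambda_r:\mathcal M\to\LL$ be the coordinates in the basis $(x_a)$.

\begin{lem}\label{lin}
For small $\eps$, we have $\beta=\sum x_a\beta_a$, where $\beta_a$ is algebraic over $\LL$ and $\val(\beta_a-\Lambda_a(\xi'))\geq An/2$. The minimal polynomial of $\beta_a$ has degree at most $8n$ and width at most $10r$.
\end{lem}

\begin{proof}
Let $\delta$ be a product of $j\leq r$ of the derivations. By Lemma~\ref{key}, $\val\delta\gamma\geq\val\gamma-O(\eps)$ for $\gamma\in\mathcal E_{m+8n}$. This applies to $\xi'$ and to $P(\xi')$. For $j\geq1$, the expression $\delta(P(y))$ is the sum of $P_y(y)\delta y$ and a polynomial in the derivatives of $y$ of lower order, with coefficients of valuation at least $-O(\eps)$. Comparing $y=\xi'$ with $y=\beta$, we obtain by induction
\begin{equation}\label{der}
\val\delta(\beta-\xi')\geq An-18nj.
\end{equation}
Moreover, $\delta\beta$ is a rational function, of degree bounded in terms of $R$, of the values at $\beta$ of derivatives of $P$. Each of these values has height at most $17$. Hence $\hgt\delta\beta$ is bounded in terms of $R$ only.

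By Lemma~\ref{reg}, the constants of the $\partial_j$ in $\K$ are the elements of $\LL$. So some generalized Wronskian $\det(\delta_ix_a)$ is non-zero, where the $\delta_i$ have order less than $r$ and $\delta_1$ is the identity. Define $\beta_a\in\K(\beta)$ by
$$\delta_i\beta=\sum_a(\delta_ix_a)\beta_a,\qquad1\leq i\leq r.$$
The same system with $\xi'$ in place of $\beta$ has the solution $\Lambda_a(\xi')$, which is killed by the derivations. By \eqref{der}, both $\beta_a-\Lambda_a(\xi')$ and $\partial_j\beta_a$ have valuation at least $An-19rn\geq An/2$. Since $\hgt\partial_j\beta_a$ is bounded in terms of $R$, \eqref{liou} gives $\partial_j\beta_a=0$. Thus $\beta_a$ is algebraic over $\LL$.

Let $n'=[\LL(\beta_1,\ldots,\beta_r):\LL]$. By Lemma~\ref{reg}, $\beta$ has $n'$ conjugates over $\K$, and all of them are roots of $P$. Hence $n'\leq8n$ and $n'\mathfrak h(\beta)\leq8+O(\eps)$. Now take $r$ algebraically independent copies $x^{(j)}$ of $(x_a)$ over $\LL$, and compute $\mathfrak h$ with all the copies of $\tau$ as constants. The matrix $(x_a^{(j)})$ is invertible, because the $x_a$ are linearly independent over $\LL$. Each $\sum_ax_a^{(j)}\beta_a$ has the same height as $\beta$. Cramer's rule gives
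$$\mathfrak h(\beta_a)\leq r\mathfrak h(\beta)+O(\eps)\leq10r/n'.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}]
Since $\beta\notin\F$, we may assume that $\beta_1\notin\LL$. By Lemma~\ref{key}, for a fixed small $\eps$ there is $g\neq0$ such that $g$ and all the $g\Lambda_1(x_W)$ lie in $\cR$ and have supports in $[0,1]$. The minimal polynomial $Q$ of $g\beta_1$ has degree between $2$ and $8n$ and width at most $10R+11$.

For $\ell\leq i\leq AnN/2$, put $y(i)=g\Lambda_1(\xi_i)$. Its support lies in $[0,1+\lim i/N]$, and $\val(g\beta_1-y(i))\geq\lim i/N$. For $i<i'$, the element $b^i(y(i')-y(i))$ has support in $[0,1+\lim(i'-i)/N]$ and depends only on the word $a_{i-\ell+1}\ldots a_{i'}$.

Let $M(C)$ be given by Theorem~\ref{alg} and $C_1$ by Lemma~\ref{blocks}. Put
$$S=16n(10R+12)\max_{2\leq C\leq C_1}M(C),$$
and apply Lemma~\ref{blocks} to good integers $\ell_1\in[SN,3SN]$. We may assume that $3C_1S\leq An/2$, since this condition on $A$ does not involve $n$. Along the ultrafilter, the integer $C$ and the pattern of equalities between the words are constant. Set $M=M(C)$, $\mu_k=b^{-i_k}$ and $y_k=y(i_k)$.

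These elements satisfy recursions as in Theorem~\ref{alg}. No element \eqref{periodic} is a root of $Q$, since $Q$ is irreducible over $\LL$. By the Newton polygon, the existence of a root $\gamma$ of $Q$ with $\val(\gamma-y_M)\geq w$ is equivalent to an inequality $\val Q(y_M)\geq\val Q^{(j)}(y_M)+jw$ for some $j\geq1$. Here it holds with $w=\val\mu_M$.

All these data lie in one ring $\Bbbk[z_1^{\pm1},\ldots,z_m^{\pm1}]$, and each $\mu_k$ is a product of powers of the $z_j$ and of a power of $b$ lying in $\Bbbk$. Substitute $z_j\mapsto z^{B_j}$, where $B$ is large and the $B_j$ are integers with $B_j/B$ very close to $\val z_j$. We choose $(B_j)$ outside finitely many hyperplanes, so that distinct terms remain distinct in the finitely many Laurent polynomials involved. Then evaluate the coefficients at an index $\nu$ for which the finitely many equalities and inequations in $\Bbbk$ that we use are true.

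Orders and degrees are now $B$ times the former ones, up to an arbitrarily small multiple of $B$. The hypotheses of Theorem~\ref{alg} hold with $h=(10R+12)B$ and $s=B\lim\ell_1/N$, but its conclusion fails. This is a contradiction.
\end{proof}

\section{Holomorphic motions and potentials}\label{motions}

It remains to prove Theorem~\ref{alg}, and the notation of the last two sections is no longer in force. Holomorphic motions were applied to moving targets in value distribution theory by Yamanoi \cite{Ya}. Describing a motion by its vector field is the approach of Chirka \cite{Ch}. Our use of rescaled subharmonic functions is in the spirit of Eremenko and Sodin \cite{ES}.

Let $Q$ and $s$ be as in Theorem~\ref{alg}, and write $z=e^{u/s}$. A prime denotes $d/du$, and periodic means of period $2\pi is$. Let $\Sigma$ be the set of $u$ for which $z$ is $1$, or a zero of the leading coefficient or of the discriminant of $Q$. Let $\lambda|du|$ be the hyperbolic metric of $\cU=\C\setminus\Sigma$. By the Gauss--Bonnet formula, the integral of $\lambda^2$ over a period strip is $O(nh)$.

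The roots of $Q$ are disjoint holomorphic graphs over the universal cover $\mathbb D$ of $\cU$. By the theorem of S\l odkowski \cite{Sl}, they extend to a partition of $\mathbb D\times\C$ into holomorphic graphs. We call any such partition a \emph{motion} and its graphs \emph{leaves}. The set of motions is invariant under deck transformations. Given a motion and a local lift of $u$ to $\mathbb D$, let $v(y)=v(u,y)$ be the derivative of the leaf through $(u,y)$, and put
$$\kappa(y_1,y_2)=\frac{v(y_1)-v(y_2)}{y_1-y_2}.$$

\begin{lem}\label{aff}
If $y_1\neq y_2$ and $y_3\neq y_4$ lie in a set of diameter at most $d$, then
\begin{equation}\label{bloch}
|\kappa(y_1,y_2)-\kappa(y_3,y_4)|\ll\lambda\log\frac{2d^2}{|y_1-y_2|\,|y_3-y_4|}.
\end{equation}
In particular, on such a set $v$ is a complex affine function up to $O(\lambda d)$. The constants are absolute.
\end{lem}

\begin{proof}
Along three leaves, $w=(y_3-y_1)/(y_2-y_1)$ omits $0$ and $1$. The Schwarz lemma and the usual lower bound for the hyperbolic metric of $\C\setminus\{0,1\}$ give
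$$|\kappa(y_1,y_3)-\kappa(y_1,y_2)|=|w'/w|\ll\lambda\,(1+|\log|w||).$$
Apply this three times, with an auxiliary point at distance about $d$ from the four given ones.
\end{proof}

The Beltrami coefficient of a motion depends holomorphically on the point of $\mathbb D$. Mollifying it shows that $v$ is a locally uniform limit of the fields of smooth holomorphic motions of $\C$ over $\mathbb D$ (see \cite[Chapters 5 and 12]{AIM}). Such fields also satisfy Lemma~\ref{aff}, and they are holomorphic along their leaves. Hence they satisfy
\begin{equation}\label{field}
|v_{\bar y}|\ll\lambda,\qquad v_{\bar u}+\bar v\,v_{\bar y}=0.
\end{equation}
The differential inequalities below are derived for these smooth fields. They pass to the limit in the sense of distributions.

\begin{lem}\label{patch}
Let $\varphi:\cU\to[-\infty,\infty)$. Suppose that for every universal covering $\pi:\mathbb D\to\cU$ we have $\varphi\circ\pi=\log\sup|F|+O(1)$ on $|t|<1/2$, where $F$ runs through a locally bounded family of continuous vector-valued maps with $|\partial F/\partial\bar t|\ll|F|$, the constants being independent of $\pi$. Then $\varphi=W+O(1)$, where $W$ is upper semicontinuous and $\Delta W\geq-O(\lambda^2)$, or $W\equiv-\infty$. The constants depend only on those of the hypothesis, and $W$ is periodic if $\varphi$ is.
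\end{lem}

\begin{proof}
Write $\bar\partial F=BF$ with a bounded matrix $B$. On a disc $|t|<t_0$ of fixed small radius, iterating the Cauchy transform gives a matrix $S$ with $\bar\partial S=BS$ and $|S-I|\leq1/2$. Then $S^{-1}F$ is holomorphic. So on this disc $\varphi\circ\pi$ is within a fixed constant $e$ of a subharmonic function $\varphi_\pi$.

Let $W(u)$ be the upper regularization of the supremum of $\varphi_\pi(t)-16e|t|^2/t_0^2$, over all $\pi$, all such $\varphi_\pi$ and all $t$ with $\pi(t)=u$. A term is at least $\varphi-2e$ if $|t|\leq t_0/4$, and at most $\varphi-3e$ if $|t|\geq t_0/2$. Near a given point, the terms that matter are therefore defined on a common neighbourhood, where their Laplacians are at least $-O(\lambda^2)$.
\end{proof}

We say that a periodic subharmonic function $W$ has \emph{type} $L$ if $W-L|\re u|$ is bounded above. Let $y$ be meromorphic on $\C$ and let $q\neq0$ be an entire function such that $qy$ is entire. We put
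$$\psi[y]=y'-v(u,y),\qquad V[y]=\log\sup|\psi[y]|,$$
where the supremum is over all motions.

\begin{lem}\label{pot}
There is a periodic subharmonic function $P$ of type $O(nh/s)$, with atoms of mass at least $1$ on $\Sigma$ and with $\Delta P$ an absolute positive multiple of $\lambda^2$ on $\cU$, such that for all $y$ and $q$
$$V[y]+2\log|q|+P=W[y]+O(1),$$
where $W[y]$ is subharmonic on $\C$ or $\equiv-\infty$. The constants are absolute. If $y$ is rational in $z$, then $e^{V[y]}/|y-\beta|$ is bounded near $z=0$ and near $z=\infty$, for any branch $\beta\neq y$ of a root of $Q$.
\end{lem}

\begin{proof}
By \eqref{field}, $\bar\partial\psi=-v_{\bar y}\bar\psi$. By \eqref{bloch}, $v=O(|y|\log|y|)$ for large $y$. So the functions $q^2\psi$ are continuous and locally bounded on the cover, and Lemma~\ref{patch} applies to them.

Let $\beta$ and $\beta^*$ be two roots. We have
$$\psi[y]=(y-\beta)'-\kappa(y,\beta)(y-\beta),$$
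and we compare $\kappa(y,\beta)$ with $\kappa(\beta,\beta^*)=(\beta-\beta^*)'/(\beta-\beta^*)$ by \eqref{bloch}. Near $\sigma\in\Sigma$, the metric satisfies $\lambda=O(|u-\sigma|^{-1}|\log|u-\sigma||^{-1})$, and Puiseux expansions give $\psi[y]=O(|y-\beta|/|u-\sigma|)$. As $\re u\to\pm\infty$, we have $\lambda=O(1/|\re u|)$, and for rational $y$ we get $\psi[y]=O(|y-\beta|)$. These bounds are uniform in the motion.

Let $e_\sigma$ be the order at $\sigma$ of the leading coefficient of $Q$. We take for $P$ the potential of a large multiple of $\lambda^2$ plus the masses $1+e_\sigma$ at the points $\sigma$, with the kernel $\log|1-z/w|$ for $|w|\geq1$ and $\log|1-w/z|$ for $|w|<1$. The total mass in a period is $O(nh)$, and the singularities of $W[y]$ on $\Sigma$ are removable.
\end{proof}

\begin{lem}\label{gap}
Let $q$ be a polynomial and $qy$ a Laurent polynomial in $z$. If $y$ is not a root of $Q$, then every Puiseux root $\beta$ satisfies
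$$\ord(\beta-y)\leq\max\{\deg y,0\}+2\deg q+O(nh).$$
\end{lem}

\begin{proof}
Multiply $Q$ by the equation of a general line crossing the graph of $y$ transversally. At the crossing point $\psi[y]\neq0$, so $W[y]\not\equiv-\infty$ for the new polynomial. If the inequality failed, $W[y]$ minus a suitable multiple of $\re u$ would tend to $-\infty$ as $\re u\to\pm\infty$, by Lemma~\ref{pot}. This contradicts the maximum principle.
\end{proof}

\begin{lem}\label{cone}
{\rm (i)} Let $W\not\equiv-\infty$ have type $L_0$, and let $L>0$. For all $u_0$ on a given vertical line, outside a set of density $O(L_0/L)$, we have
$$W(u_0+u)\leq W(u_0)+L|u|\qquad(u\in\C).$$

{\rm (ii)} Let $|r|>\pi L$. A subharmonic function on $\C$ bounded above by both $O(1)+L|u|$ and $O(1)+r\re u+L|u|$ is identically $-\infty$.
\end{lem}

\begin{proof}
Take the line to be $\re u=0$. Let $\widehat W$ be the Poisson extension to both sides of the values of $W$ on the line, plus $L_0|\re u|$. Then $\widehat W\geq W$, with equality on the line, so $\widehat W$ is subharmonic. Since it is even in $\re u$, its derivative in $|\re u|$ is the Poisson integral of a positive measure. Hence, on each side, $\pm2\partial\widehat W$ is a holomorphic function of $z^{\mp1}$ in the unit disc, with non-negative real part and value $L_0$ at the centre. Its non-tangential maximal function is in weak $L^1$, with norm $O(L_0)$ \cite{Gar}. This gives (i) when $|\operatorname{Im}u|\leq|\re u|$. The general case follows because $\widehat W$ increases with $|\re u|$.

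In (ii), the means over large circles tend to $-\infty$.
\end{proof}

\section{Proof of Theorem \ref{alg}}\label{proofalg}

Assume that there are counterexamples, indexed by $\nu$, with fixed $b$ and $C$ and with $M\to\infty$. Then $P$ has type $o(1)$. From now on, $C$ denotes various constants independent of $\nu$.

\subsection{Normalization}
Every subshift contains a uniformly recurrent word. After passing to a subsequence and shifting the indices, the words therefore converge to a uniformly recurrent word $(a_k)_{k\in\mathbb Z}$. All limits and all statements for large $\nu$ are taken along a non-principal ultrafilter. Let $\cO_K$ be the set of $k>0$ such that $a_{k+j}=a_j$ for $|j|\leq K$.

We divide the variable $y$ by $\mu_0$. This subtracts $\log|\mu_0|$ from each $W[y]$ and preserves Lemma~\ref{aff}. We may thus assume that $\mu_0=1$. Write $\mu_k=\mu_k(0)e^{r_ku}$, so that $1/C\leq r_{k+1}-r_k\leq C$, and put $f_k=(y_k-y_0)/(1-\mu_k)$.

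We may \emph{recode} the word, by cutting it at all indices having the same neighbourhood of radius $K$ as $0$ and taking the pieces as new letters. This preserves uniform recurrence and only increases $C$. Each old set $\cO_K$ contains a new one, and conversely.

The $\mathbb Q$-span of the letter counts of $a_0\ldots a_{k-1}$, for $k\in\cO_K$, is independent of $K$ when $K$ is large. After recoding with such a $K$, the following holds.
\begin{itemize}
\item[(A)] For every $K$, each $\log|m_a|$ is a linear combination of the $\log|\mu_k|$, $k\in\cO_K$, with coefficients independent of $\nu$.
\end{itemize}

Call \emph{sparse} the value at these monomials $m_a$ of a polynomial over $\mathbb Z$ that is independent of $\nu$. Quotients of sparse polynomials form a field, and the $f_k$ are linear forms over this field in the symbols $X_a$. The span $\mathcal S$ of the forms $f_k-f_l$, for $k,l\in\cO_K$, is independent of $K$ when $K$ is large. We recode again with such a $K$. Property (A) persists. Since $y_k-y_0=(1-\mu_k)f_k$, the forms $e_a=X_a/(1-m_a)$ attached to the new letters are all congruent modulo $\mathcal S$.

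Choose an ergodic measure on the orbit closure of the word. Translate $u$ so that the mean of $\log|m_a|$ for this measure vanishes on $\re u=0$, and put
$$G=1+\max_a\big|\log|m_a(0)|\big|.$$
By (A), each term of a sparse polynomial has modulus $e^{O(G)}$ on this line. When we collect the terms with a given power of $z$, we get an integer multiple of the least power of $b$ involved. Now a monic polynomial with $d\geq2$ terms has modulus less than $\eta$ only on a subset of the unit circle of measure $O_d(\eta^{1/(d-1)})$ \cite{La}. Hence a non-zero sparse polynomial has modulus at least $e^{-O(G)}$ on the line, outside a set of arbitrarily small density.

Choose a letter $a^-$ with $|m_{a^-}(0)|$ minimal and put $q=1-m_{a^-}$. We replace $y_k$ by $y_k+\mu_ke_{a^-}$, and accordingly $X_a$ by $(1-m_a)(e_a-e_{a^-})$. The differences $f_k-f_l$ are unchanged, the $qy_k$ are Laurent polynomials, and the following holds.
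\begin{itemize}
\item[(B)] For every $K$, each $X_a$ is a linear combination of the $f_k-f_l$, $k,l\in\cO_K$, whose coefficients are quotients of sparse polynomials.
\end{itemize}

The new $X_a$ are not all zero. Otherwise the $y_k$ would all be equal to one function. Taking $a_k=a^-$, we see that this function is of the form \eqref{periodic}, so it is not a root of $Q$. Taking $k$ large then contradicts Lemma~\ref{gap}. Thus
$$\Xi=\log\max_a|qX_a|$$
is a subharmonic function of type $C$. By Lemma~\ref{pot}, the functions $W[y_k]-\log|\mu_k|$ also have type $C$, uniformly in $k$.

Below, $\Omega$ will be the maximum of $\Xi+P$ and of finitely many functions of this type. Its type does not depend on their number. By Lemma~\ref{cone}, there is therefore a constant $L$, independent of that choice, such that after moving the origin along the line $\re u=0$ we have
\begin{equation}\label{cones}
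\Omega\leq\Omega(0)+L|u|,\qquad\Xi\leq\Xi(0)+L|u|,\qquad P\leq P(0)+o(1)|u|.
\end{equation}
We take $L$ so large that at least half of the origins are suitable. Fix $K$ with $r_K>4L$ and fix the relations (B) for this $K$. We also require their denominators to have modulus at least $e^{-O(G)}$ at the origin. Put
$$N_0=e^{\Xi(0)},\qquad N=e^{\Omega(0)-P(0)}\geq N_0.$$

\subsection{The case where $G$ is bounded}
Choose $k_1$ larger than $k+K$ for all $k$ occurring in the relations (B), and choose $j\in\cO_{k_1}$. We form $\Omega$ with the indices $0\leq k\leq k_1+j$.

By \eqref{cones}, $P-P(0)\to0$ in $L^1_{\rm loc}$, and so its Riesz measure tends to zero. Hence $\Sigma$ leaves every compact set, and $\lambda$ and $P-P(0)$ tend to zero locally uniformly. Choose a motion that nearly maximizes $\max_k|q^2\psi[y_k](0)|$. The limits
$$\Psi_k=\lim q^2\psi[y_k]/N,\qquad Y_k=\lim q^2(y_k-y_0)/N_0$$
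are entire functions. They satisfy $|\Psi_k|\ll|\mu_k|e^{L|u|}$, and the $Y_k$ are not all zero. Put $\theta=\lim N_0/N$. If $\theta=0$, the $\Psi_k$ are not all zero either.

By Lemma~\ref{aff}, $v$ is affine on the points $y_k$, up to an error that vanishes in the limit. So there is a meromorphic function $\phi$ such that
$$\Psi_k-\Psi_0=\theta Y_k'-\phi Y_k\qquad(0\leq k\leq k_1+j).$$
If $\theta=0$, then $\phi\neq0$, for otherwise the $\Psi_k$ would be equal, hence zero by Lemma~\ref{cone}(ii). In this case we put $E_k=\Psi_k$. If $\theta>0$, we put $E_k=\Psi_{k+j}/\mu_j-\Psi_k$; since $Y_{k+j}-Y_j=\mu_jY_k$, we get $E_k-E_0=\theta r_jY_k$. In both cases
$$E_k-E_0=\phi_1Y_k,\qquad|E_k|\ll|\mu_k|e^{L|u|}\qquad(0\leq k\leq k_1),$$
with $\phi_1$ meromorphic and non-zero.

For $k\in\cO_K$ with $k+K\leq k_1$, we have $Y_{k+K}-Y_k=\mu_kY_K$, and therefore
$$E_k/\mu_k-E_0=E_{k+K}/\mu_k-E_K.$$
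By Lemma~\ref{cone}(ii), both sides vanish. Hence $Y_k/(1-\mu_k)=-E_0/\phi_1$ does not depend on $k$. By (B), $qX_a/N_0\to0$ for every $a$. This contradicts the definition of $N_0$.

\subsection{The case where $G$ tends to infinity}
The blocks now have very different sizes. We shall cut the expansion at places where it is locally small. The resulting truncations follow leaves so closely that the ratios of their differences can hardly vary, and an area estimate will show that this is impossible.

Write $u=G\zeta$, $\zeta=x+i\vartheta$ and $\delta_k=G^{-1}\log|\mu_k(0)|$, so that $|\delta_{k+1}-\delta_k|\leq1$. We keep the notation $\delta_k$ and $r_k$ for the limits. By the ergodic theorem,
\begin{itemize}
\item[(C)] there are arbitrarily long intervals $[p_0,p_1]$ on which $\delta_p-\delta_{p_0}=o(p_1-p_0)$ uniformly.
\end{itemize}

The numbers $\lim G^{-1}\log|m_a(0)|$ have mean zero and are not all zero. The one for $a^-$ is thus negative, and the one for some letter $a^+$ is positive. Put
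$$q^+=1-1/m_{a^+},\qquad y^+=y_0+X_{a^+}/(1-m_{a^+}).$$
The function $y^+$ is the former $y_0$ plus $e_{a^+}$, so $q^+y^+$ is a Laurent polynomial. There is a constant $0<x_1<1$ such that $q\to1$ uniformly on $x\leq2x_1$ and $q^+\to1$ uniformly on $x\geq-2x_1$. We form $\Omega$ with $W[y^+]$, defined by means of $q^+$, and with the indices $|k|\leq k_\nu$, where $k_\nu\leq G$ tends slowly to infinity.

The \emph{level} of a sequence of functions $\varphi_\nu$ is the limit of $\varphi_\nu(G\zeta)/G$ in $L^1_{\rm loc}$. If these quotients are subharmonic and locally bounded above, the level exists and is subharmonic or $\equiv-\infty$. Moreover, a continuous upper bound for the level holds for the quotients up to $o(1)$, locally uniformly \cite[Section 3.2]{Ho}. For holomorphic $g$, we write $[g]$ for the level of $\log|g|$. Note that $[g']\leq[g]$.

\medskip
\noindent{\it Step 1: the slope of $v$ has essentially constant size.}
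Let $y^\circ=y_0+\chi_0(y^+-y_0)$, where $\chi_0$ is a smooth function of $\re u$ that increases from $0$ to $1$ on $[-1,1]$. Put
$$\Omega^*(u)=\sup_w\,(\Omega(w)-L|u-w|),\qquad\varrho=e^{\Omega^*-P}.$$
The function $y^\circ$ has no poles, $\Omega^*$ is $L$-Lipschitz, and \eqref{cones} gives $\varrho(0)=N$. By the definition of $\Omega$ and Lemma~\ref{aff},
\begin{equation}\label{centre}
|\bar\partial y^\circ|+|\partial y^\circ-v(y^\circ)|\ll(1+\lambda)\varrho.
\end{equation}

Let $\chi$ be a smooth bump function of integral $1$ on the unit disc, and let $\chi_u(y)=\varrho^{-2}\chi((y-y^\circ)/\varrho)$. Define $\kappa(u)=\int v_y\chi_u=-\int v\,\partial_y\chi_u$, the integrals being over the $y$-plane. By Lemma~\ref{aff}, $\kappa=\kappa(y^\circ,y^\circ+\varrho)+O(\lambda)$. Using \eqref{field} and integrating by parts, we find
\begin{align*}
\bar\partial\kappa={}&\int\overline{(v-v(y^\circ))}\,v_{\bar y}\,\partial_y\chi_u+\overline{(v(y^\circ)-\partial y^\circ)}\int v_y\,\partial_{\bar y}\chi_u\\
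&-\bar\partial y^\circ\int v_y\,\partial_y\chi_u+\bar\partial\varrho\int v_y\,\partial_\varrho\chi_u.
\end{align*}
The first term is $O(\lambda(|\kappa|+\lambda))$. The last three integrals vanish when $v$ is affine, so they are $O(\lambda/\varrho)$. With \eqref{centre}, this gives
$$|\bar\partial\kappa|\ll\lambda\,(|\kappa|+1+\lambda+|\partial P|).$$
Since $|\bar\partial\partial P|\ll\lambda^2$, Lemma~\ref{patch} applies, with the vectors $F=(\kappa,1,dt/du,\partial P)$, to
$$\Theta=\log\,(\sup|\kappa|+1+\lambda+|\partial P|).$$
As in the proof of Lemma~\ref{pot}, $e^\Theta$ is $O(1/|u-\sigma|)$ near $\sigma\in\Sigma$ and is bounded as $\re u\to\pm\infty$. Hence $\Theta+CP$ is within $O(1)$ of a subharmonic function of type $o(1)$.

This construction does not depend on the position of the origin on the line. We may therefore require this function also to satisfy the last inequality of \eqref{cones}. Put $T=e^{\Theta(0)}\geq1$. Then $P-P(0)$ and $\Theta-\log T$ have level zero. In particular, $\int\lambda^2=o(G)$ over any disc $|u|\leq CG$, and $\lambda$ and $\partial P$ tend to zero in measure on compact sets of the $\zeta$-plane.

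\medskip
\noindent{\it Step 2: comparison of levels.}
For two functions $y$ and $y^*$, put $d=\varrho+|y-y^\circ|+|y^*-y^\circ|$. By \eqref{bloch},
\begin{equation}\label{diff}
\psi[y]-\psi[y^*]=(y-y^*)'-\Big(\kappa+O\Big(\lambda\log\frac{2d^2}{\varrho|y-y^*|}\Big)\Big)(y-y^*).
\end{equation}

We claim that $N\leq TN_0e^{O(G)}$. Suppose not. Then $\Omega(0)$ is attained by $W[y]-\log|\mu_k|$, where $y=y_k$ with $k=k(\nu)$, or $y=y^+$ and $k=0$. Take $y^*=y_l$, with $|l|\leq k_\nu$ and $|l-k|$ fixed and large. Locally in $\zeta$, and outside a set of small measure, the right-hand side of \eqref{diff} is at most
$$|\mu_k|N_0e^{O(G)}\big(T+G^2+\log(N/N_0)\big).$$
After division by $|\mu_k|N$, its logarithm has level $-\infty$. So $V[y]-\log|N\mu_k|$ and $V[y_l]-\log|N\mu_k|$ have the same level. By \eqref{cones} and Lemma~\ref{cone}(ii), the level of $W[y]-\log|\mu_k|-\Omega(0)$ is then $-\infty$. This is impossible, since this function vanishes at $0$. The claim is proved.

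Let $\langle y\rangle$ be the level of $W[y]-P(0)-\log(TN_0)$. By the claim,
\begin{equation}\label{yk}
\langle y_k\rangle\leq\delta_k+r_kx+L|\zeta|+C,
\end{equation}
uniformly in $k$. Now let $y$ and $y^*$ be of the form $y_k+N_0E/q$, with $k$ fixed and $E$ entire and locally $e^{O(G)}$ in $\zeta$. Since $\log(N/N_0)\leq\log T+O(G)$, Step~1 and \eqref{diff} give, on the strip $|x|<2x_1$,
\begin{equation}\label{comp}
\langle y\rangle\leq\max\{\langle y^*\rangle,[(y-y^*)/N_0]\}.
\end{equation}
The same estimates bound the positive parts in $L^1_{\rm loc}$, so these levels exist. If moreover $\lim G^{-1}\log T>0$, then $\sup|\kappa|=Te^{o(G)}$ in measure, and the term in $\kappa$ dominates in \eqref{diff}. In that case
\begin{equation}\label{big}
\max\{\langle y\rangle,\langle y^*\rangle\}\geq[(y-y^*)/N_0].
\end{equation}

\medskip
\noindent{\it Step 3: a Fourier transform.}
We view $g_k=\mu_kqX_{a_k}/N_0$ as a function of $\zeta$ and set
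$$\widehat g_k(\omega)=\frac G{2\pi i}\int_{i\mathbb R}g_k\,e^{G(\zeta^2-\omega\zeta)}d\zeta,\qquad\text{so that}\qquad g_k\,e^{G\zeta^2}=\int_{\mathbb R}\widehat g_k\,e^{G\omega\zeta}d\omega.$$
Moving the contour to $x=(\re\omega-r_k)/4$ and using \eqref{cones}, we obtain
\begin{equation}\label{gauss}
|\widehat g_k(\omega)|\leq\exp G\big(\delta_k+C-(\re\omega-r_k)^2/8\big)\qquad(|\operatorname{Im}\omega|\leq1).
\end{equation}
In what follows, sums are over $|j|<k_\nu$. Put $\Phi=\sum_j\widehat g_j$ and
$$E_k=e^{-G\zeta^2}\Big(\int_{-\infty}^{r_k}\sum_{j\geq k}\widehat g_j\,e^{G\omega\zeta}d\omega-\int_{r_k}^{\infty}\sum_{j<k}\widehat g_j\,e^{G\omega\zeta}d\omega\Big).$$
The modified truncations $\tilde y_k=y_k+N_0E_k/q$ satisfy
\begin{equation}\label{window}
\frac{q(\tilde y_l-\tilde y_k)}{N_0}=e^{-G\zeta^2}\int_{r_k}^{r_l}\Phi\,e^{G\omega\zeta}d\omega.
\end{equation}
Let $\gamma_k=\lim G^{-1}\log\max_{[r_k,r_{k+1}]}|\Phi|$. By \eqref{gauss},
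\begin{equation}\label{Ek}
\gamma_k\leq\delta_k+C,\qquad[E_k]\leq\delta_k+r_kx+|\zeta|^2+C.
\end{equation}
The terms with $|j-k|$ large satisfy these bounds with $C$ replaced by an arbitrarily large negative constant. Up to such errors, $\gamma_k-\delta_k$ and $E_k/\mu_k$ depend only on the letters near $k$. We refer to this as \emph{locality}.

We claim that some $\gamma_k$ is finite. Suppose not, and write $\equiv$ for equality up to a function $g$ with $[g]=-\infty$. By \eqref{window}, $E_k\equiv g_k+\cdots+g_{l-1}+E_l$ for $k<l$. Let $l\to+\infty$ when $x\leq-C$, and $k\to-\infty$ when $x\geq C$. By \eqref{Ek}, this gives $[E_k]\leq\delta_k+r_kx+L|\zeta|$ for $|x|\geq C$. By the Phragm\'en--Lindel\"of principle in a strip, the same bound holds everywhere up to a constant.

For $k\in\cO_K$ we have $E_k/\mu_k-E_0\equiv E_{k+K}/\mu_k-E_K$, so Lemma~\ref{cone}(ii) gives $E_k\equiv\mu_kE_0$. Hence $q(y_k-y_0)/N_0\equiv(1-\mu_k)E_0$. By (B), $[qX_a/N_0]=-\infty$ for every $a$, which contradicts the definition of $N_0$. This proves the claim.

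\medskip
\noindent{\it Step 4: a peak between two valleys.}
Let $J$ be a large integer and put $\Gamma_i=\max\{\gamma_i,\ldots,\gamma_{i+J-1}\}$. By the claim, locality and uniform recurrence,
\begin{equation}\label{floor}
\Gamma_i\geq\delta_k-C\qquad(i\leq k\leq i+J),
\end{equation}
with $C$ independent of $J$. In particular, $\Gamma_i-\delta_i$ depends only on the letters in a bounded neighbourhood of $i$.

The sequence $\Gamma_i$ is not constant. Otherwise $\delta_k$ would vanish on some $\cO_{K'}$, in contradiction with (A). Every value of $\Gamma_{i+1}-\Gamma_i$ recurs with bounded gaps, so by (C) both signs occur. Hence there are $i<j<l$ with
$$\Gamma_j>\gamma:=\max\{\Gamma_i,\Gamma_l\}.$$
Put $k_1=i$, $k_2=l+J$ and $g=q(\tilde y_{k_2}-\tilde y_{k_1})/N_0$. We shall show that, for $J$ large,
\begin{equation}\label{valley}
\langle\tilde y_k\rangle\leq\gamma-\re\zeta^2+r_kx+C|x|\qquad(k=k_1,k_2,\ |x|\leq x_1),
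\end{equation}
and that at some point $\zeta_1$ of the imaginary axis
\begin{equation}\label{peak}
[g](\zeta_1)>\gamma-\re\zeta_1^2.
\end{equation}

For $k=i$ and $k=i+J$, let $\varphi_k=\langle\tilde y_k\rangle-\gamma+\re\zeta^2$. By \eqref{yk}, \eqref{comp}, \eqref{Ek} and \eqref{floor}, we have $\varphi_k\leq C+r_kx$ on $|x|\leq x_1$, with $C$ independent of $J$. Let $m$ be the least non-negative upper bound for both functions on $x=0$. The three lines theorem gives
$$\varphi_k\leq m+r_kx+C|x|.$$
By \eqref{comp} and \eqref{window}, each of the two functions is at most the maximum of the other one and of $\max\{r_ix,r_{i+J}x\}$. If $m>0$, both are therefore at most $m+\min\{r_ix,r_{i+J}x\}+C|x|$ on a narrow strip around $x=0$. When $r_{i+J}-r_i>2C$, averaging over small circles of fixed radius shows that their supremum on $x=0$ is less than $m$. Thus $m=0$. This proves \eqref{valley} for $k_1$, and the pair $l$, $l+J$ gives it for $k_2$.

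There is $\omega_0\in[r_{i+J},r_l]$ with $|\Phi(\omega_0)|=e^{G(\Gamma_j+o(1))}$. By \eqref{gauss} and \eqref{floor}, the function $\Phi_1=\Phi\,e^{-G(\omega-\omega_0)^2}$ satisfies
$$|\Phi_1(\omega)|\leq\exp G\big(\Gamma_j+C-(\re\omega-\omega_0)^2/2\big)\qquad(|\operatorname{Im}\omega|\leq1).$$
Its transform $\int\Phi_1e^{iG\omega\vartheta}d\omega$ is therefore at most $e^{G(\Gamma_j+C-|\vartheta|)}$. For $J$ large, the part of this integral outside $[r_{k_1},r_{k_2}]$ is at most $e^{G(\Gamma_j-1)}$.

By \eqref{window}, the modulus of the remaining part is at most a Gaussian average of $|g(i\vartheta)|e^{-G\vartheta^2}$, a function which is $e^{O(G)}$ everywhere. If \eqref{peak} failed on the whole axis, this average would be at most $e^{G(\gamma+o(1))}$, locally uniformly. Fourier inversion at $\omega_0$ would then give $\Gamma_j\leq\max\{\gamma,\Gamma_j-1\}$, which is false. This proves \eqref{peak}.

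Inequalities \eqref{valley} and \eqref{peak} are incompatible with \eqref{big}. Hence $T=e^{o(G)}$.

\medskip
\noindent{\it Step 5: an area estimate.}
Let $\mathcal P$ be the set of integers $p$ such that the word agrees with its shift by $p$ on a large fixed neighbourhood of $[k_1,k_2]$. This set has bounded gaps. For $p\in\mathcal P$, put $\sigma_p=\mu_{k_1+p}/\mu_{k_1}$.

By locality, \eqref{valley} holds for $\tilde y_{k+p}$, where $k=k_1,k_2$, with $[\sigma_p]$ added to the right-hand side. By locality and \eqref{comp}, this remains true if we replace $E_{k+p}$ by $\sigma_pE_k$ in the definition of $\tilde y_{k+p}$, and we do so. In view of \eqref{peak}, there is $\eta>0$ such that, for all small $\eps$,
\begin{equation}\label{margin}
\langle\tilde y_{k+p}\rangle\leq[\sigma_p]+[g](\zeta_1)-3\eta\qquad\text{on }D(\zeta_1,3\eps),
\end{equation}
for $k=k_1,k_2$ and all $p\in\mathcal P$.

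Take an interval $[p_0,p_1]$ as in (C), with endpoints in $\mathcal P$, and let $r=r_{k_1+p_1}-r_{k_1+p_0}$. (The bounded shift by $k_1$ does not affect (C).) Let $F$ be the vector with entries
$$q(\tilde y_{k_2+p}-\tilde y_{k_1+p})/N_0\qquad\text{and}\qquad q(\tilde y_{k_1+p'}-\tilde y_{k_1+p})/N_0,$$
where $p$ runs through $\mathcal P\cap[p_0,p_1]$ and $p'$ is its successor in this set, if any. The entries of the first kind are the $\sigma_pg$. Every entry has the form $\sigma_pg^{(\tau)}$, where the $g^{(\tau)}$ form a finite list independent of the interval. We discard the entries with $[g^{(\tau)}]=-\infty$.

We estimate in two ways the Riesz mass $\mathcal A$ of $G^{-1}\log\|F\|$ on $D(\zeta_1,\eps)$. By (C), the level of $\log\|F/\sigma_{p_0}\|$, divided by $r$, tends to $\max\{0,x\}$ in $L^1_{\rm loc}$ as $r\to\infty$. Hence, for $r$ large and then $\nu$ large,
\begin{equation}\label{lower}
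\mathcal A\geq\eps r/4.
\end{equation}

For the upper bound, fix a small absolute constant $c_0$, and then a small $\theta>0$. Let $\mathfrak m$ be the sum of the Riesz measures on $D(\zeta_1,3\eps)$ of $G^{-1}\log|g|$, of $G^{-1}P$, and of small fixed multiples of the $G^{-1}\log|g^{(\tau)}|$. Since $[g](\zeta_1)$ is finite, we can choose $\eps$ and these multiples so that $\mathfrak m$ has total mass at most $\theta$. Call $\zeta\in D(\zeta_1,\eps)$ \emph{bad} if
\begin{equation}\label{cartan}
\mathfrak m\big(\overline D(\zeta,\rho)\big)\geq\theta\sqrt{\rho/(c_0\eps)}
\end{equation}
for some $\rho>0$, and \emph{good} otherwise.

At a good point, the Green potential of $\mathfrak m$ in $D(\zeta_1,3\eps)$ is at most $\theta(2+\log(6/c_0))$. By Harnack's inequality and the upper semicontinuity of $[g]$, the least harmonic majorant of $G^{-1}\log|g|$ is at least $[g](\zeta_1)-\eta/2$ on $D(\zeta_1,\eps)$ when $\eps$ is small. So, for $\theta$ small, we have at good points
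$$G^{-1}\log|g|\geq[g](\zeta_1)-\eta,\qquad G^{-1}(P-P(0))\geq-\eta.$$
At these points the discarded entries are negligible, and \eqref{margin} gives $|\psi[\tilde y_{k+p}]|\leq e^{-\eta G/2}N_0\|F\|$. By Lemma~\ref{aff}, $F'$ is then a scalar multiple of $F$ up to $O_r((\lambda+e^{-\eta G/2})\|F\|)$. In the variable $u$, it follows that
$$\Delta\log\|F\|=2\,\frac{\|F\wedge F'\|^2}{\|F\|^4}\ll_r\lambda^2+e^{-\eta G}.$$
Since $\int\lambda^2=o(G)$, the good points contribute $o(1)$ to $\mathcal A$.

For each bad point, take the largest $\rho$ satisfying \eqref{cartan}. By Vitali's lemma, the bad points are covered by discs $D(w_i,5\rho_i)$, where the $\overline D(w_i,\rho_i)$ are disjoint discs of this kind. Then $\sum\sqrt{\rho_i/(c_0\eps)}\leq1$, and so $\sum\rho_i\leq c_0\eps$.

The mass of $D(w_i,5\rho_i)$ is at most an absolute constant times $\rho_i^{-1}$ times the integral of $|\nabla G^{-1}\log\|F/\sigma_{p_0}\||$ over $D(w_i,10\rho_i)$. By the Riesz decomposition of the functions $\log|g^{(\tau)}|$, this gradient at $\zeta$ is at most
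$$r+C'+C'\int\frac{d\mathfrak m(w)}{|\zeta-w|},$$
with $C'$ independent of $r$. The maximality of $\rho_i$ gives
$$\int\min\Big\{1,\frac{\rho_i}{|w-w_i|}\Big\}\,d\mathfrak m(w)\ll\theta\sqrt{\rho_i/(c_0\eps)}.$$
Summing over $i$, we obtain
$$\mathcal A\leq C_2c_0\eps r+C''+o(1),$$
where $C_2$ is absolute and $C''$ is independent of $r$. If $c_0<1/(8C_2)$ and $r$ is large, this contradicts \eqref{lower}. The proof of Theorem~\ref{alg} is complete.\qed

\section{Concluding remarks}

The alternative in Theorem~\ref{main} can be read from the digits. By \cite{AB11}, an irrational number of sublinear complexity is a Liouville number exactly when the ratios $|UV^t|/|UV|$ are unbounded, where $UV^t$ runs through the prefixes of its expansion. Thus the class of every such number is now determined. For example, the aperiodic linearly recurrent sequences, which include the aperiodic fixed points of primitive morphisms, give $S$-numbers in every base.

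Algebraically dependent transcendental numbers belong to the same class \cite{Bu}. Hence an irrational non-Liouville number of sublinear complexity is algebraically independent of each $T$-number and of each $U$-number.

Our arguments rely on compactness and give no explicit value for $A$. They also leave open the analogue of Becker's conjecture for automatic continued fractions proposed in \cite{AC}, since Section~\ref{transfer} uses in an essential way that $\xi$ depends linearly on the values of its blocks.

\end{document}
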